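\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\der}{\,\mathrm{d}}
\newcommand{\bfu}{\mathbf{u}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfy}{\mathbf{y}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
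\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title[Breather solutions to the compressible Euler equations]{Existence of breather solutions to the compressible Euler equations in planar, cylindrical and spherical geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q31, 35B10; Secondary: 35L72, 76N10}
\keywords{compressible Euler equations, breather solutions, shock-free sound waves, Wigner--von Neumann coefficients}

\begin{abstract}
We study the compressible Euler equations for an ideal gas in $\R^d$, $d\geq1$, without walls, forces or damping. We prove that they have smooth, irrotational, time-periodic solutions which tend to a constant state at infinity (breathers). In fact every smooth, positive, even and periodic function of time, whatever its amplitude, is the pressure at the center of such a solution. Velocity and pressure approach their limits faster than any power of $\abs{\bfx}$, and the entropy and its derivatives do so at the rate $\abs{\bfx}^{-1+o(1)}$. A nonexistence theorem shows that the exponent $-1$ is optimal for the entropy gradient. Breathers also exist arbitrarily close to every constant state. In one dimension this gives arbitrarily small data in any Sobolev space whose acoustic waves never form a shock and never decay. The proof surrounds an oscillating core with a cladding of entropy layers which reflects all of its harmonics.
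\end{abstract}

\maketitle

\section{Introduction and exemplary results}

We show that a gas filling the whole space can carry a sound wave which stays in one place and repeats itself forever. The wave does not radiate and does not steepen into a shock. It may be planar, cylindrical or spherical, and its amplitude may be large. It is held in place by layers of varying entropy, which are part of the solution and fade out at infinity. We first state the equations, then review the literature, and then give examples.

\medskip

The density $\rho>0$, velocity $\bfu$, pressure $p>0$ and entropy $S$ of an ideal gas with adiabatic exponent $\gamma>1$ obey the Euler equations
\begin{equation}\label{eq:euler}
\begin{aligned}
&\rho_t+\nabla\cdot(\rho\bfu)=0, &\qquad& \rho(\bfu_t+\bfu\cdot\nabla\bfu)+\nabla p=0,\\
&S_t+\bfu\cdot\nabla S=0, && p=\ee^S\rho^\gamma
\end{aligned}
\end{equation}
for $(\bfx,t)\in\R^d\times\R$. For classical solutions \eqref{eq:euler} is equivalent to conservation of mass, momentum and energy. A solution is called \emph{radial} if $\rho$ and $p$ depend only on $(\abs{\bfx},t)$ and $\bfu=u(\abs{\bfx},t)\,\bfx/\abs{\bfx}$. Radial solutions are irrotational. The cases $d=1,2,3$ are the planar, cylindrical and spherical geometries.

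\medskip

One line of work on \eqref{eq:euler} says that sound waves do not last. For isentropic plane waves, compressions steepen into shocks \cite{Lax} and the solutions then decay \cite{GlimmLax}. Breakdown theorems for compactly supported perturbations of a constant state are due to John \cite{John} and Liu \cite{Liu} in one dimension, and to Sideris \cite{Sideris} and Godin \cite{Godin} in three. Chen, Pan and Zhu \cite{CPZ} treat large one-dimensional data with entropy of bounded variation. Global smooth solutions on $\R^d$ do exist, for example expanding flows \cite{Grassin} and steady vortices \cite{FanelliFeireisl}, but these carry no persistent acoustic oscillation.

A second line of work says that a varying entropy can prevent shocks. This was first seen in weakly nonlinear models by Majda, Rosales and Schonbek \cite{MRS} and by Pego \cite{Pego}. The results closest to ours are those of Temple and Young \cite{TY1,TY2}. For generic entropy profiles they obtain time-periodic solutions of \eqref{eq:euler}. These are one-dimensional, have small amplitude, and are either periodic in space or confined between walls. On the line, LeVeque and Yong \cite{LeVequeYong} (for layered elastic media) and Ketcheson and Russo \cite{KetchesonRusso} (for gases) give numerical and asymptotic evidence of shock-free solitary waves on a periodic background. In all of these works the medium oscillates without decay, or walls send the wave back through it.

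This leaves the question whether a periodic sound wave can persist in a gas which tends to a \emph{constant} state at infinity. The usual expectation, described for instance in the introduction of \cite{KetchesonRusso}, is that the acoustic and entropy parts of a localized disturbance separate, after which the acoustic part forms shocks and decays. We answer the question affirmatively in every dimension. We are not aware of an earlier construction of a localized time-periodic sound wave for \eqref{eq:euler}, in any dimension and at any amplitude.

\medskip

Our starting point is the construction of breathers for quasilinear Maxwell equations by Ohrem and Reichel \cite{OR}. They divide a waveguide into a nonlinear core and a layered linear cladding. The cladding reflects \emph{all} harmonics produced by the core at once: each harmonic has a decaying fundamental solution, which they compute from propagation matrices. A periodic solution in the core then extends to a breather if, harmonic by harmonic, its boundary data point in the decaying direction. For semilinear equations, media which reflect all harmonics go back to \cite{BCLS}; see also \cite{HOR}. We carry this mechanism over to gas dynamics, where the entropy takes the place of the refractive index.

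\subsection{Examples of our results}

\begin{definition}\label{def:breather}
A \emph{breather} with period $T>0$ and far field $(\bar\rho,\bar p)\in(0,\infty)^2$ is a $C^1$-solution of \eqref{eq:euler} on $\R^d\times\R$ which is $T$-periodic in $t$, is not stationary, and satisfies $(\rho,\bfu,p)\to(\bar\rho,0,\bar p)$ as $\abs{\bfx}\to\infty$, uniformly in $t$. A smooth function is \emph{rapidly decreasing} if it and all its space-time derivatives are $\calO(\abs{\bfx}^{-K})$ for every $K$, uniformly in $t$.
\end{definition}

\begin{theorem}\label{thm:example}
Let $\gamma>1$ and $T>0$.
\begin{itemize}
\item[(i)] Let $d=1$, $s\in\N$ and $\bar\rho,\bar p,\delta>0$. There is a smooth breather with period $T$ such that
\[
\sup_{t\in\R}\,\norm{(\rho-\bar\rho,\bfu,p-\bar p)(\cdot,t)}_{H^s(\R)}\leq\delta .
\]
\item[(ii)] Let $d=3$ and $0<A<1$. There is a smooth radial breather with period $T$ and central pressure $p(0,t)=1+A\cos(2\pi t/T)$.
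\end{itemize}
In both cases $\bfu$ and $p-\bar p$ are rapidly decreasing, where $\bar p$ is the far field pressure. In particular the energy $\int_{\R^d}\bigl(\frac12\rho\abs{\bfu}^2+\frac{p-\bar p}{\gamma-1}\bigr)\der\bfx$ converges absolutely.
\end{theorem}

\subsection{Discussion of the examples}

By (i), smallness in a Sobolev space $H^s(\R)$ does not force a sound wave either to break or to decay. In (ii) the ratio of the largest to the smallest pressure can be as large as one likes.

Two features of the Maxwell problem in \cite{OR} are missing here. There the equation is elliptic in the core, so that the matching problem can be solved by minimization, and it is linear in the cladding. The Euler equations are hyperbolic and quasilinear everywhere, and we do not use a variational method. On the other hand the entropy is not a given coefficient, so we are free to choose it. We therefore match in the opposite order. We solve outwards from the center, and we choose each layer of the cladding so that its decaying directions are those of the wave which arrives at it.

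One layer reduces finitely many harmonics by a fixed factor. It is a sum of resonant oscillations, as in the constructions of embedded eigenvalues by von Neumann and Wigner \cite{vNW}, Naboko \cite{Naboko} and Simon \cite{Simon}. Gluing such pieces with adapted phases is a technique of Jitomirskaya and Liu \cite{JL} for linear problems. In our problem the nonlinearity keeps feeding all harmonics and loses a derivative. The main estimate is that one layer increases \emph{every} Sobolev norm of the wave by essentially the same factor at most, however many harmonics the layer acts on. This lets us halve the wave layer after layer, before a shock can form.

Large amplitudes need a second device. Where the density falls off like a small multiple of $\abs{\bfx}^{-2}$, the outward evolution is close to a nonlinear heat equation in which $\log\abs{\bfx}$ acts as time and $t$ acts as space. This heat flow flattens any signal. The breathers in (ii) thus consist of a small dense core surrounded by weak entropy ripples.

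\subsection{Outline of paper}

Section~\ref{sec:main} contains the general results. In Section~\ref{sec:reduction} we reduce \eqref{eq:euler} to a scalar equation with a free coefficient. Section~\ref{sec:layer} treats one layer, Section~\ref{sec:cladding} the whole cladding, and Section~\ref{sec:core} the core. The existence proofs are completed in Section~\ref{sec:proof}, and Section~\ref{sec:nonexistence} proves the nonexistence result. Two appendices contain the local theory and the estimates for the heat equation.

Some questions remain open. Our entropy profile depends on the wave which it traps. Unlike \cite{TY1,TY2}, we say nothing about prescribed profiles, and we do not obtain the traveling waves seen in \cite{KetchesonRusso}. We make no claim about stability. We also do not know whether the central pressure of a radial breather must be even about some time.

\section{Main results}\label{sec:main}

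Throughout, $d\in\N$ and $\gamma>1$ are fixed, and $\partial^\alpha$ denotes a derivative in space and time.

\subsection{Breathers of arbitrary amplitude}

\begin{theorem}\label{thm:main}
Let $T,\bar\rho>0$, and let $p_0\in C^\infty(\R)$ be positive, even, $T$-periodic and not constant. Then there exist $\bar p>0$ and a radial $C^\infty$-breather with period $T$ and far field $(\bar\rho,\bar p)$ such that
\[
p(0,t)=p_0(t)\quad\text{for all }t\in\R .
\]
The functions $\bfu$ and $p-\bar p$ are rapidly decreasing, and $\partial^\alpha(\rho-\bar\rho)=\calO(\abs{\bfx}^{-\beta})$ uniformly in $t$ for every $\alpha$ and every $\beta\in(0,1)$.
\end{theorem}

\subsection{Breathers near a constant state}

If the central pressure is almost constant, then the whole solution, including the entropy, can be taken almost constant.

\begin{theorem}\label{thm:small}
Let $T,\bar\rho,\bar p,\delta>0$, $j_0\in\N$ and $\beta_0\in(0,1)$. Let $\varphi\in C^\infty(\R)$ be even, $T$-periodic and not constant. For all sufficiently small $\eps>0$ there is a radial $C^\infty$-breather with period $T$, far field $(\bar\rho,\bar p)$ and the decay properties of Theorem~\ref{thm:main}, such that $p(0,\cdot)$ is a constant multiple of $1+\eps\varphi$ and
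\begin{equation}\label{eq:small}
\sup_{\R^d\times\R}\,(1+\abs{\bfx})^{\beta_0}\,\abs{\partial^\alpha(\rho-\bar\rho,\bfu,p-\bar p)}\leq\delta\quad\text{for }\abs{\alpha}\leq j_0 .
\end{equation}
\end{theorem}

Part (i) of Theorem~\ref{thm:example} follows from Theorem~\ref{thm:small} with $j_0=s$ and $\beta_0=\frac34$. Part (ii) is a special case of Theorem~\ref{thm:main}.

\subsection{Optimality of the decay}

Our breathers satisfy $\nabla S=\calO(\abs{\bfx}^{-\beta})$ for every $\beta<1$. The value $\beta=1$ is impossible.

\begin{theorem}\label{thm:nonexistence}
There is no radial breather with either of the following properties.
\begin{itemize}
\item[(i)] $\nabla S=\calO(\abs{\bfx}^{-1})$ and $\abs{\bfu}+\abs{p-\bar p}=\calO(\abs{\bfx}^{-K})$ for every $K$, uniformly in $t$.
\item[(ii)] $d=1$ and $\int_\R\max_t\abs{S_x(x,t)}\der x<\infty$.
\end{itemize}
\end{theorem}

\section{Reduction to a scalar profile equation}\label{sec:reduction}

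The system \eqref{eq:euler} is invariant under the scalings
\begin{equation}\label{eq:scaling}
(\rho,\bfu,p)\mapsto(\lambda_1\rho,\lambda_2\bfu,\lambda_1\lambda_2^2\,p)(\lambda_3\bfx/\lambda_2,\lambda_3t),\qquad\lambda_1,\lambda_2,\lambda_3>0 .
\end{equation}
It is therefore enough to construct breathers with $T=2\pi$ and $(\bar\rho,\bar p)=(\gamma,1)$ whose central pressure is a constant multiple of the given function.

Let $\T=\R/2\pi\Z$. For a function $f$ on $\T$ we write $\avg{f}$ for its mean, $\norm{f}_\infty$ for its maximum norm, and
\[
\norm{f}_s^2=\sum_{k\in\Z}\max\{1,\abs{k}\}^{2s}\abs{\hat f_k}^2,\qquad s\in\N_0 .
\]
If $\avg{f}=0$, then $\norm{f}_s=\norm{\partial_t^sf}_0\leq\norm{f_t}_s$. The projection onto the harmonics $\abs{k}\leq N$ is denoted by $\Pi_N$. All constants may depend on $d$ and $\gamma$.

\medskip

We label the particles by $\bfy\in\R^d$ and put $y=\abs{\bfy}$. The flow map is $\Phi(\bfy,t)=r(y,t)\,\bfy/y$, and its Jacobian determinant is $J=(r/y)^{d-1}r_y$. At the point $(\Phi(\bfy,t),t)$ we make the ansatz
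\begin{equation}\label{eq:ansatz}
\bfu=\Phi_t,\qquad\rho=\gamma\,a(y)P(y)\,J^{-1},\qquad p=P(y)\,J^{-\gamma}
\end{equation}
with positive functions $a$ and $P$. Then $\rho J$ and $p\rho^{-\gamma}$ are constant along particle paths, so the equations for mass and entropy hold. The momentum equation reads $\rho\,r_yr_{tt}+p_y=0$. After multiplication by $r_y/(\gamma p)$ it becomes $r_{yy}=Q+\frac{P'}{\gamma P}\,r_y$, where
\begin{equation}\label{eq:Q}
Q\coloneqq a\,c\,r_{tt}-(d-1)\,r_y\Bigl(\frac{r_y}{r}-\frac1y\Bigr),\qquad
c\coloneqq\Bigl(\frac ry\Bigr)^{\nu}r_y^{\gamma+1},\qquad\nu\coloneqq(d-1)(\gamma-1).
\end{equation}
We want each particle to be labeled by its mean position, that is $\avg{r}=y$. This forces $P'=-\gamma\avg{Q}P$ and leads to the profile equation
\begin{equation}\label{eq:profile}
r_{yy}=Q-\avg{Q}\,r_y,\qquad y>0,\ t\in\T .
\end{equation}
The coefficient $a$ is free. The gas at rest corresponds to $r=y$, and we write
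\[
\xi\coloneqq r-y,\qquad U\coloneqq(\xi_t,\xi_y),\qquad\norm{U}_s^2=\norm{\xi_t}_s^2+\norm{\xi_y}_s^2 .
\]
On functions of mean zero, the linearization of \eqref{eq:profile} at $r=y$ is
\[
-\xi_{yy}-\tfrac{d-1}{y}\xi_y+\tfrac{d-1}{y^2}\xi+a(y)\xi_{tt}=0 .
\]
For $d=1$ and $d=2$ these are the linear slab and cylinder equations of \cite{OR}.

\begin{proposition}\label{prop:reconstruction}
Let $a>0$ and $h>0$ be smooth functions of $y^2\in[0,\infty)$ and of $(y^2,t)\in[0,\infty)\times\T$, respectively. Suppose that $r=yh$ solves \eqref{eq:profile}, that $r_y>0$, and that $r\to\infty$ as $y\to\infty$. Let $P>0$ solve $P'=-\gamma\avg{Q}P$. Then \eqref{eq:ansatz} defines a smooth, radial, $2\pi$-periodic solution of \eqref{eq:euler} on $\R^d\times\R$, and $p(0,t)=P(0)\,h(0,t)^{-d\gamma}$.
\end{proposition}

\begin{proof}
The map $\Phi=h\,\bfy$ is smooth. For each $t$ it is a bijection of $\R^d$ with $J=h^{d-1}r_y>0$, hence a diffeomorphism. The function $Q=a\,c\,y\,h_{tt}-(d-1)r_yh_y/h$ is $y$ times a smooth function of $(y^2,t)$, so $P$ is a smooth function of $y^2$. Thus the fields are smooth. By the computation above they solve \eqref{eq:euler} for $\bfx\neq0$, and by continuity everywhere. At the origin $J=h^d$.
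\end{proof}

As in \cite{TY1}, we use the material variable $y$ as the evolution variable and work with functions which are even in $t$. We call Cauchy data $(r,r_y)$ at a point $y>0$ \emph{admissible} if both functions are smooth, even and positive on $\T$, with $\avg{r}=y$ and $\avg{r_y}=1$. The following local result is derived from standard hyperbolic theory in Appendix~\ref{app:local}.

\begin{lemma}\label{lem:local}
Let $a$ be smooth and positive on $I=[y_0,y_1]\subset(0,\infty)$. For admissible data at $y_0$, equation \eqref{eq:profile} has a unique smooth solution on a maximal subinterval of $I$ starting at $y_0$, and its data remain admissible. If $r,r_y\geq1/K$ and $\norm{U}_2\leq K$ on this subinterval, then the solution exists on all of $I$. In that case $\sup_I\norm{U}_s$ is bounded in terms of $s,K,I,a$ and $\norm{U(y_0)}_s$, for every $s\geq2$.
\end{lemma}

\section{Reflection of finitely many harmonics}\label{sec:layer}

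Fix $\chi\in C_c^\infty((0,1))$ with $\chi\geq0$ and $\int\chi=3$. Given real numbers $N,L\geq1$ and phases $\vartheta_l\in\R$, we define a \emph{layer} on $I=[y_0,y_0+L]$ by
\begin{equation}\label{eq:layer}
a(y)=1-\frac4L\,\chi\Bigl(\frac{y-y_0}{L}\Bigr)\sum_{1\leq l\leq N}\frac{\sin(2ly+2\vartheta_l)}{l}.
\end{equation}
Then $a=1$ near both ends of $I$, and
\begin{equation}\label{eq:layer_bounds}
\abs{a-1}\leq CN/L,\qquad\abs{a^{(j)}}\leq C_jN^j/L\quad(j\geq1).
\end{equation}
We first study how single harmonics propagate through a layer.

\begin{lemma}\label{lem:linear}
There is a constant $C_*\geq1$, depending only on $\chi$, such that the following holds for $L\geq C_*N^6$. We have $\frac12\leq a\leq2$ and $\abs{a'}\leq\frac18$. Let $1\leq k\leq N^2$ be an integer, let $\phi$ be a real solution of $\phi''+k^2a\phi=0$ on $I$, and put $z=(k\phi-\ii\phi')\ee^{-\ii ky}$. Then:
\begin{itemize}
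\item[(a)] $\abs{z(y)}\leq2\ee^3\abs{z(y')}$ whenever $y_0\leq y'\leq y\leq y_0+L$.
\item[(b)] If $k\leq N$ and $z(y_0)\in\ee^{\ii\vartheta_k}\R$, then $\abs{z(y_0+L)}\leq\frac18\abs{z(y_0)}$.
\end{itemize}
\end{lemma}

\begin{proof}
The bounds on $a$ follow from \eqref{eq:layer_bounds}. The function $z$ solves the real-linear equation
\[
z'=Az\coloneqq\tfrac{\ii k}{2}(a-1)\bigl(z+\ee^{-2\ii ky}\bar z\bigr).
\]
We expand the sines in \eqref{eq:layer} into exponentials and write $A=A_0+A_1$. Here $A_0z=-L^{-1}\chi\,\ee^{2\ii\vartheta_k}\bar z$ if $k\leq N$, and $A_0=0$ otherwise. The remainder $A_1z$ is a sum of at most $4N$ terms. Each is the product of $z$ or $\bar z$, a constant of modulus at most $k$, and a factor $L^{-1}\chi\,\ee^{2\ii ny}$ with $n\in\Z\setminus\{0\}$.

Put $B(y)=\int_{y'}^yA_1$. Integration by parts gives $\norm{B}\leq CN^3/L$, and clearly $\norm{A}+\norm{A_0}\leq CN^3/L$. The function $\tilde z=z-Bz$ satisfies
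\[
\tilde z'=A_0\tilde z+(A_0B-BA)z,\qquad\tilde z(y')=z(y').
\]
The propagator of $A_0$ has norm at most $\ee^3$. If $z_0'=A_0z_0$ and $z_0(y')=z(y')$, then Duhamel's formula yields
\[
\abs{z(y)-z_0(y)}\leq CN^6L^{-1}\sup_{[y',y]}\abs{z}.
\]
For large $C_*$ this implies (a), and then $\abs{z-z_0}\leq\frac1{16}\abs{z(y')}$. In case (b) take $y'=y_0$. On the line $\ee^{\ii\vartheta_k}\R$ the map $A_0$ is multiplication by $-\chi/L$, so $z_0(y_0+L)=\ee^{-3}z(y_0)$. Since $\ee^{-3}+\frac1{16}<\frac18$, the claim follows.
\end{proof}

Next we differentiate the nonlinear equation in time.

\begin{lemma}\label{lem:differentiated}
There is $\eta_0>0$ with the following property. Consider a solution of \eqref{eq:profile} with admissible data, at a point $y\geq1$ where $\frac12\leq a\leq2$ and $\norm{U}_2\leq\eta_0$. Then $r/y$, $r_y$ and $c$ take values in $[\frac12,2]$, and
\[
\norm{c-1}_\infty+\norm{c_t}_\infty+\norm{c_y}_\infty\leq C\norm{U}_2 .
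\]
For $s\geq2$ the function $W=\partial_t^s\xi$ satisfies
\begin{equation}\label{eq:W}
W_{yy}-a(cW_t)_t=f,\qquad\norm{f}_0\leq\bigl(2d/y+C_s\norm{U}_2\bigr)\norm{U}_s .
\end{equation}
\end{lemma}

\begin{proof}
With $q=\xi_y-\xi/y$ we have
\[
c=(1+\xi/y)^\nu(1+\xi_y)^{\gamma+1},\qquad
Q=a\,c\,\xi_{tt}-\frac{d-1}{y}\Bigl(q+\frac{q^2}{1+\xi/y}\Bigr).
\]
By Sobolev embedding, $\xi,\xi_t,\xi_y,\xi_{tt},\xi_{ty}$ are bounded by $C\norm{U}_2$. The same then holds for $Q$ and, by \eqref{eq:profile}, for $\xi_{yy}$. This proves the pointwise claims. Applying $\partial_t^s$ to \eqref{eq:profile} gives
\[
f=a[\partial_t^s,c]\xi_{tt}-ac_tW_t-\avg{Q}W_y-\frac{d-1}{y}\,\partial_t^s\frac{q^2}{1+\xi/y}-\frac{d-1}{y}\,\partial_t^sq .
\]
The last term is bounded in $L^2$ by $2dy^{-1}\norm{U}_s$. By \eqref{eq:moser} the others are bounded by $C_s\norm{U}_2\norm{U}_s$.
\end{proof}

The following proposition is the central estimate of the paper. What matters is that $\Gamma$ depends neither on $N$ nor on $s$.

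\begin{proposition}\label{prop:layer}
There exist $\Gamma\geq1$, $\delta_0\in(0,1)$ and constants $\Lambda_s>0$, $s\geq2$, with the following property. Let admissible data be given at $y_0\geq1$, let $N\geq1$, and suppose that
\begin{equation}\label{eq:layer_conditions}
C_*N^6\leq L\leq\delta_0y_0,\qquad N^2L\,\norm{U(y_0)}_2\leq\delta_0 .
\end{equation}
Then the phases in \eqref{eq:layer} can be chosen so that the solution of \eqref{eq:profile} exists on $I=[y_0,y_0+L]$ and satisfies
\begin{itemize}
\item[(a)] $\norm{U(y)}_s\leq\Gamma\exp\bigl(\Lambda_sN^2L\norm{U(y_0)}_2\bigr)\norm{U(y_0)}_s$ for all $y\in I$ and $s\geq2$,
\item[(b)] $\norm{\Pi_NU(y_0+L)}_2\leq\frac14\norm{U(y_0)}_2$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume $U(y_0)\neq0$. Since $\xi$ is even, its Fourier coefficients are real. For $1\leq k\leq N$ choose $\vartheta_k$ such that
\[
\bigl(k\hat\xi_k(y_0)-\ii\hat\xi_k'(y_0)\bigr)\ee^{-\ii ky_0}\in\ee^{\ii\vartheta_k}\R .
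\]
This is the matching condition. We work on a subinterval of $I$, starting at $y_0$, on which the solution exists and $\norm{U}_2\leq K$ for some $K\leq\eta_0$. Constants $C$ without an index do not depend on $s,N,L,K,y_0$.

\emph{Step 1: splitting.} Let $W=\partial_t^s\xi$, $W^\flat=\Pi_{N^2}W$ and $V=W-W^\flat$. By \eqref{eq:W},
\begin{align*}
W^\flat_{yy}-aW^\flat_{tt}&=f^\flat\coloneqq\Pi_{N^2}\bigl[f+a((c-1)W_t)_t\bigr],\\
V_{yy}-a(cV_t)_t&=f^\sharp\coloneqq f-f^\flat+a((c-1)W^\flat_t)_t .
\end{align*}
The operator $\partial_t\Pi_{N^2}$ has norm at most $N^2$ on $L^2$. Lemma~\ref{lem:differentiated} therefore gives
\[
\norm{f^\flat}_0+\norm{f^\sharp}_0\leq\omega_s\norm{U}_s,\qquad\omega_s\coloneqq C/y_0+C_sN^2K .
\]

\emph{Step 2: low harmonics.} We apply Lemma~\ref{lem:linear}(a) and Duhamel's formula to each harmonic of $W^\flat$, and sum using Minkowski's inequality. This gives
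\begin{equation}\label{eq:low}
\norm{\Pi_{N^2}U(y)}_s\leq2\ee^3\Bigl(\norm{U(y_0)}_s+\omega_s\int_{y_0}^y\norm{U}_s\Bigr).
\end{equation}

\emph{Step 3: high harmonics.} The usual energy estimate would lose a factor $\exp(C\int\abs{a'})$, which depends on $N$. We use a corrected energy of the type introduced by Tarama \cite{Tarama}. With $b=a'/(2a^{3/2})$ let
\[
E=\avg{a^{-1/2}V_y^2+a^{1/2}c\,V_t^2+b\,VV_y}.
\]
We have $\abs{b}\leq\frac14$ and $\norm{V}_0\leq N^{-2}\norm{V_t}_0$. Hence $E$ is equivalent to $\norm{V_t}_0^2+\norm{V_y}_0^2$, with absolute constants. Using the equation for $V$ and integrating by parts in $t$, we find
\begin{align*}
\partial_y\avg{a^{-1/2}V_y^2+a^{1/2}cV_t^2}&=\avg{-bV_y^2+abcV_t^2+a^{1/2}c_yV_t^2+2a^{-1/2}V_yf^\sharp},\\
\partial_y\avg{bVV_y}&=\avg{bV_y^2-abcV_t^2+b'VV_y+bVf^\sharp}.
\end{align*}
In the sum, the first two terms of each line cancel. By \eqref{eq:layer_bounds} we have $\abs{b'}\leq CN^2/L$, so $\abs{\avg{b'VV_y}}\leq CE/L$. The term with $c_y$ is at most $CK\norm{U}_s\sqrt E$. Altogether
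\[
E'\leq CL^{-1}E+C\omega_s\norm{U}_s\sqrt E .
\]
Since $I$ has length $L$, it follows that $\norm{(1-\Pi_{N^2})U(y)}_s$ also satisfies the bound \eqref{eq:low}, with $C$ in place of $2\ee^3$.

\emph{Step 4: conclusion.} Adding the two bounds and using Gronwall's lemma, we obtain $\Gamma_0\geq1$, independent of $s$, such that
\begin{equation}\label{eq:gronwall}
\norm{U(y)}_s\leq\Gamma_0\exp(\Gamma_0\omega_sL)\norm{U(y_0)}_s .
\end{equation}
Take $K=3\Gamma_0\norm{U(y_0)}_2$. By \eqref{eq:layer_conditions} we have $K\leq3\Gamma_0\delta_0$ and $\omega_2L\leq C\delta_0$. For small $\delta_0$ we thus have $K\leq\eta_0$, and \eqref{eq:gronwall} improves $\norm{U}_2\leq K$ to $\norm{U}_2\leq\frac23K$. By continuity and Lemma~\ref{lem:local}, the solution exists on $I$ and satisfies \eqref{eq:gronwall} there. Since $\omega_sL\leq C\delta_0+C_sN^2LK$, this is (a) with $\Gamma=2\Gamma_0$.

Finally we repeat Step~2 with $s=2$ for the harmonics $k\leq N$. By the choice of the phases, Lemma~\ref{lem:linear}(b) applies to the homogeneous part, and
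\[
\norm{\Pi_NU(y_0+L)}_2\leq\tfrac18\norm{U(y_0)}_2+2\ee^3\omega_2LK\leq\bigl(\tfrac18+C\delta_0\bigr)\norm{U(y_0)}_2 .
\]
For small $\delta_0$ this is (b).
\end{proof}

\section{Construction of the cladding}\label{sec:cladding}

We now stack infinitely many layers, each acting on enough harmonics to halve the wave.

\begin{proposition}\label{prop:cladding}
Let $j_0\in\N$ and $\beta_0,\delta\in(0,1)$. There exist $s_*\geq3$, $R\geq1$ and $\eps_0>0$ with the following property. For all admissible data at $y=R$ with $\norm{U(R)}_{s_*}\leq\eps_0$ there is a smooth $a\colon[R,\infty)\to[\frac12,2]$, equal to $1$ near $R$, such that the solution of \eqref{eq:profile} exists on $[R,\infty)$ and:
\begin{itemize}
\item[(a)] $\xi$ is rapidly decreasing, and $\partial_y^j(a-1)=\calO(y^{-\beta})$ for all $j\geq0$, $\beta\in(0,1)$.
\item[(b)] $y^{\beta_0}\abs{\partial_y^j(a-1)}\leq\delta$ for $0\leq j\leq j_0$.
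\item[(c)] If $U(R)\to0$ in $C^\infty(\T)$, then $\sup y^2\abs{\partial^\alpha\xi}\to0$ for $\abs{\alpha}\leq j_0+2$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the layers.} We may assume $U(R)\neq0$. Put $\theta(s)=\sqrt{\log(4\Gamma)/(s-2)}$ and fix $s_*\geq3$ so large that $\theta_0\coloneqq\theta(s_*)$ satisfies
\[
\theta_0\leq\min\{\tfrac1{12},\tfrac12\delta_0\},\qquad(j_0+1)\theta_0<1-\beta_0 .
\]
Let $M_s=\ee^{\Lambda_s}\norm{U(R)}_s$ and $\eps=M_{s_*}$. For $n\in\N_0$ let $s_n$ be the largest integer $s\in[s_*,s_*+n]$ with $M_s\leq2^n\eps$. Then $s_0=s_*$, the sequence $(s_n)$ is nondecreasing, and $s_n\to\infty$. Define
\[
\theta_n=\theta(s_n),\quad N_n=\ee^{(n+1)\theta_n^2},\quad y_0=R,\quad y_{n+1}=\ee^{\theta_n}y_n,\quad L_n=y_{n+1}-y_n .
\]
The sequence $(\theta_n)$ is nonincreasing and tends to $0$. Hence $\log y_n=o(n)$ and $\log y_{n+1}\geq(n+1)\theta_n$. From $s_n-2\leq(n+1)(s_*-2)$ we get $(n+1)\theta_n^2\geq\theta_0^2$. Consequently $y_n\to\infty$ and $\theta_n\log y_{n+1}\geq\theta_0^2$. It follows that
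\begin{equation}\label{eq:parameters}
N_n\leq y_{n+1}^{\theta_n},\qquad
\frac{\theta_0^2\,y_{n+1}}{2\log y_{n+1}}\leq\tfrac12\theta_ny_{n+1}\leq L_n\leq2\theta_ny_n\leq\delta_0y_n .
\end{equation}
In particular $N_n^6\leq y_{n+1}^{1/2}$. So $L_n\geq C_*N_n^6$ for all $n$, if $R$ is large in terms of $\theta_0$.

By \eqref{eq:layer_bounds} and \eqref{eq:parameters}, any layer with parameters $N_n,L_n$ on $[y_n,y_{n+1}]$ satisfies
\[
\abs{\partial_y^j(a-1)}\leq C_j\,\theta_0^{-2}\,y_{n+1}^{(j+1)\theta_n-1}\log y_{n+1},\qquad j\geq0 .
\]
Since $\theta_n\to0$, this gives the claim on $a$ in (a). It also gives (b) once $R$ is large enough, independently of the data. We fix such an $R$.

As $N_n^2\leq L_n\leq y_n\leq R\ee^{n/12}$, we have
\begin{equation}\label{eq:summable}
\sum_{n\geq0}N_n^2L_n\,2^{-n}\eps\leq3R^2\eps\leq\delta_0,
\end{equation}
provided that we take $\eps_0=\delta_0\ee^{-\Lambda_{s_*}}/(3R^2)$.

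\emph{Step 2: induction.} We claim that Proposition~\ref{prop:layer} can be applied on the intervals $[y_n,y_{n+1}]$ in turn, and that
\begin{equation}\label{eq:induction}
\norm{U(y_n)}_2\leq2^{-n}\eps,\qquad
\sup_{[y_n,y_{n+1}]}\norm{U}_s\leq\Gamma^{n+1}M_s\quad(s\geq2).
\end{equation}
The first bound holds for $n=0$. Suppose that it holds for all indices up to $n$. Then \eqref{eq:layer_conditions} is satisfied at $y_n$, by Step~1. Multiplying the estimates of Proposition~\ref{prop:layer}(a) for the layers $0,\dots,n$ and using \eqref{eq:summable}, we get the second bound. Since $N_n^{s_n-2}=(4\Gamma)^{n+1}$, the harmonics not treated by the layer satisfy
\[
\norm{(1-\Pi_{N_n})U(y_{n+1})}_2\leq N_n^{2-s_n}\,\Gamma^{n+1}M_{s_n}\leq4^{-n-1}2^n\eps=2^{-n-2}\eps .
\]
By Proposition~\ref{prop:layer}(b) also $\norm{\Pi_{N_n}U(y_{n+1})}_2\leq2^{-n-2}\eps$. This closes the induction. The coefficient $a$ equals $1$ near each $y_n$, so $a$ and $\xi$ are smooth on $[R,\infty)$.

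\emph{Step 3: decay.} On $[y_n,y_{n+1}]$ we have $\norm{U}_2\leq C2^{-n}\eps$, by Proposition~\ref{prop:layer}(a). Given $k\geq2$, we interpolate this with the second bound in \eqref{eq:induction}. Because $\Gamma$ does not depend on $s$, we can choose $s=s(k)$ so large that
\begin{equation}\label{eq:decay}
\sup_{[y_n,y_{n+1}]}\norm{U}_k\leq C\,2^{-n/2}(\eps+M_s).
\end{equation}
As $\log y_{n+1}=o(n)$, all $t$-derivatives of $\xi$ and $\xi_y$ decay faster than any power of $y$. The function $Q$ depends smoothly on $(a,1/y,\xi,\xi_y,\xi_{tt})$ and vanishes for $\xi=0$, and all derivatives of $a$ are bounded. Differentiating \eqref{eq:profile} and using induction on the number of $y$-derivatives, we see that $\xi$ is rapidly decreasing.

For $\abs{\alpha}\leq j_0+2$ this induction involves only derivatives of $a$ up to order $j_0$. By (b), these are bounded independently of the data. Now (c) follows from \eqref{eq:decay} and $y_{n+1}^2\leq R^2\ee^{(n+1)/6}\leq2R^22^{n/2}$.
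\end{proof}

\section{Construction of the core}\label{sec:core}

The cladding accepts any sufficiently small wave. In this section we start from an arbitrary signal at the center and produce a small wave at $y=R$.

\begin{proposition}\label{prop:core}
Let $h_0\in C^\infty(\T)$ be even and positive with $\avg{h_0}=1$, and let $R\geq1$, $s\geq2$, $\eps_0>0$. There exist positive smooth functions $a$ of $y^2\in[0,R^2]$ and $h$ of $(y^2,t)\in[0,R^2]\times\T$ such that $r=yh$ solves \eqref{eq:profile} with admissible data on $(0,R]$, and
\[
h(0,\cdot)=h_0,\qquad a=1\text{ near }y=R,\qquad\norm{U(R)}_s\leq\eps_0 .
\]
If $\norm{h_0-1}_{s+4}$ is small enough, we can take $a\equiv1$. With this choice, $h\to1$ in $C^\infty([0,R^2]\times\T)$ as $h_0\to1$ in $C^\infty(\T)$.
\end{proposition}

Let $\tau=\log y$, denote $\partial_\tau$ by a dot, and put $m=y^2a$. For $r=yh$ we have $r_y=h+\dot h$ and $yr_{yy}=\dot h+\ddot h$. When $\avg{h}=1$, equation \eqref{eq:profile} becomes the damped wave equation
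\begin{equation}\label{eq:damped}
\ddot h+d\,\dot h=\calQ-\avg{\calQ}(h+\dot h),\qquad
\calQ\coloneqq m\,c\,h_{tt}-(d-1)\frac{\dot h^2}{h},
\end{equation}
with $c=h^\nu(h+\dot h)^{\gamma+1}$. We only use smooth $m>0$ such that
\begin{equation}\label{eq:m}
0\leq\dot m\leq2m,\qquad m\,\ee^{-2\tau}\text{ is constant near }\tau=-\infty .
\end{equation}
Damped wave equations behave diffusively on long scales, a principle which for gas dynamics goes back to Hsiao and Liu \cite{HsiaoLiu}. Accordingly we introduce the slow variable $\sigma(\tau)=\int_{-\infty}^\tau m$ and compare $h$ with the solution of
\begin{equation}\label{eq:heat}
d\,G_\sigma=G^\kappa G_{tt}-\avg{G^\kappa G_{tt}}\,G,\qquad G|_{\sigma=0}=h_0,\qquad\kappa\coloneqq\nu+\gamma+1 .
\end{equation}
The next lemma is proved in Appendix~\ref{app:heat}.

\begin{lemma}\label{lem:heat}
Problem \eqref{eq:heat} has a smooth solution for all $\sigma\geq0$. It is even in $t$ and satisfies $\avg{G}=1$, $G\geq\min h_0/\max h_0$ and
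\[
\norm{G(\sigma)-1}_k\leq C\ee^{-\lambda\sigma}\norm{h_0-1}_k\qquad(k\geq1).
\]
Here $C,\lambda>0$ depend only on $k$ and on upper bounds for $1/\min h_0$ and $\norm{h_0}_{C^1}$.
\end{lemma}

From now on $G$ stands for $G(\sigma(\tau),t)$. For a solution $h$ of \eqref{eq:damped} with $\avg{h}=1$, and for $s\geq2$, we put $w=h-G$ and
\[
X=\norm{w_t}_s,\qquad Z=\norm{\dot w}_s,\qquad D=\norm{G-1}_{s+4},\qquad
\calE=\frac{Z^2}{m}+\avg{c\,(\partial_t^sw_t)^2}.
\]

\begin{lemma}\label{lem:energy}
There are $\eta\in(0,1)$ and $C>0$, depending only on $s$ and on upper bounds for $1/\min h_0$ and $\norm{h_0}_{s+4}$, such that the following holds for every $m$ with \eqref{eq:m}. Wherever $X,Z,mD\leq\eta$, we have $h\geq1/C$, $h+\dot h\geq1/C$, $X^2\leq C\calE$, and
\[
\dot\calE\leq Cm\,\calE+C(\dot m+m^3)D^2 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:heat} we have $D\leq C$. Equation \eqref{eq:heat} gives $\norm{G_\sigma}_{s+2}+\norm{G_{\sigma\sigma}}_s\leq CD$, and so
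\[
\norm{\dot G}_s\leq CmD,\qquad\norm{\ddot G}_s\leq C(\dot m+m^2)D,\qquad\norm{\dot h}_s\leq Z+CmD .
\]
Since $\avg{w}=0$ we also have $\norm{w}_{s+1}=X$. For small $\eta$ it follows that $h$, $h+\dot h$ and $c$ are bounded below, that $\norm{h}_{s+1}+\norm{c}_s\leq C$, and that $\norm{c-G^\kappa}_s\leq C(X+Z+mD)$.

Subtracting $m$ times \eqref{eq:heat} from \eqref{eq:damped} gives $\ddot w+d\,\dot w-mc\,w_{tt}=F$, where
\begin{align*}
F={}&-\ddot G+m(c-G^\kappa)G_{tt}-m\bigl[\avg{c\,h_{tt}}(h+\dot h)-\avg{G^\kappa G_{tt}}G\bigr]\\
&-(d-1)\bigl[\dot h^2/h-\avg{\dot h^2/h}(h+\dot h)\bigr].
\end{align*}
Thus $W=\partial_t^sw$ satisfies
\[
\ddot W+d\,\dot W-m(cW_t)_t=\tilde F\coloneqq\partial_t^sF+m[\partial_t^s,c]w_{tt}-mc_tW_t .
\]
The bounds above and \eqref{eq:moser} yield
\[
\norm{\tilde F}_0\leq C\bigl[(\dot m+m^2)D+m(X+Z)+Z^2\bigr].
\]
From \eqref{eq:damped} we get $\norm{\dot h}_\infty+\norm{\ddot h}_\infty\leq C(m+Z)$, hence $\norm{\dot c}_\infty\leq C(m+Z)$. Using $\dot m\geq0$, $d\geq1$ and $X\leq1$ we obtain
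\begin{align*}
\tfrac12\dot\calE&=-\frac{\dot m}{2m^2}Z^2-\frac dmZ^2+\frac1m\avg{\tilde F\dot W}+\tfrac12\avg{\dot c\,W_t^2}\\
&\leq-(1-C\eta)\frac{Z^2}{m}+C\frac Zm\bigl[(\dot m+m^2)D+mX\bigr]+CZ^2+CmX^2 .
\end{align*}
Choose $\eta$ with $C\eta\leq\frac12$. By Young's inequality the first two terms together are at most $C(\dot m^2/m+m^3)D^2+CmX^2$. The claim follows because $\dot m^2/m\leq2\dot m$ and $Z^2\leq m\calE$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
With $C$ from Lemma~\ref{lem:energy}, define the nondecreasing function
\[
\calI(\tau)=C\int_{-\infty}^\tau\ee^{C(\sigma(\tau)-\sigma(\tau'))}\bigl[(\dot m+m^3)D^2\bigr](\tau')\der\tau',
\]
which tends to $0$ as $\tau\to-\infty$. Let $\tau_R=\log R$.

\emph{Step 1: choice of $m$.} We find $m$ with \eqref{eq:m}, equal to $\ee^{2\tau}$ near $\tau_R$, for which
\begin{equation}\label{eq:three}
\calI(\tau_R),\qquad\sup_{\tau\leq\tau_R}mD,\qquad D(\tau_R)
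\end{equation}
are as small as we please. Let $\Sigma\geq1$, $\mu\in(0,1)$ and $\tau_1=\frac12\log\mu<\tau_R$. Put $m=\ee^{2\tau}$ for $\tau\geq\tau_1$. Continue $m$ to the left by $\dot m=2(1-\chi_\ell)m$. Here $\chi_\ell\in C_c^\infty((-\infty,\tau_1);[0,1])$, $\ell\geq0$, is a continuous family with $\chi_0=0$ and with $\chi_\ell=1$ on $[\tau_1-\ell,\tau_1-1]$ for $\ell\geq2$. The value $\sigma(\tau_1)$ equals $\mu/2$ for $\ell=0$ and tends to infinity with $\ell$. We choose $\ell$ such that $\sigma(\tau_1)=\Sigma$.

On $(-\infty,\tau_1]$ we have $m\leq\mu$, $D\leq C$ and $\int(\dot m+m^3)\leq\mu+\mu^2\Sigma$. On $[\tau_1,\tau_R]$ we have $m\leq R^2$ and $D\leq C\ee^{-\lambda\Sigma}$, and $\sigma$ increases by at most $R^2/2$. Hence
\[
\calI(\tau_R)\leq C_R\bigl(\ee^{C\Sigma}(\mu+\mu^2\Sigma)+\ee^{-2\lambda\Sigma}\bigr),\qquad
D(\tau_R)+\sup_{\tau\leq\tau_R}mD\leq C_R(\mu+\ee^{-\lambda\Sigma}).
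\]
It suffices to choose first $\Sigma$ large and then $\mu$ small. If $\norm{h_0-1}_{s+4}$ is small, then by Lemma~\ref{lem:heat} the quantities \eqref{eq:three} are already small for $m=\ee^{2\tau}$, that is for $a\equiv1$.

\emph{Step 2: existence.} For $\tau_0<\tau_R$ we solve \eqref{eq:damped} with data $(h,\dot h)=(G,\dot G)$ at $\tau_0$. These data are admissible, and $\calE(\tau_0)=0$. As long as $X,Z\leq\eta$, Lemma~\ref{lem:energy} and Gronwall's lemma give $\calE\leq\calI$, and therefore $X^2+Z^2\leq(C+R^2)\calI(\tau_R)$. If the quantities \eqref{eq:three} are small, continuity and Lemma~\ref{lem:local} show that the solution exists on $[\tau_0,\tau_R]$ and satisfies $\calE\leq\calI$ there.

For any $s'>s$, the same argument applies with $s'$ in place of $s$ up to some point $\tau(s')$ independent of $\tau_0$, because the corresponding $\calI$ and $mD$ tend to $0$ at $-\infty$. On $[\tau(s'),\tau_R]$ the norms of order $s'$ are then bounded by Lemma~\ref{lem:local}, uniformly in $\tau_0$. Derivatives in $\tau$ are controlled by the equation. By the Arzel\`a--Ascoli theorem, the solutions converge in $C^\infty_{\mathrm{loc}}((-\infty,\tau_R]\times\T)$ along a sequence $\tau_0\to-\infty$.

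The limit $h$ solves \eqref{eq:damped} with admissible data and inherits all these bounds. In particular, in every Sobolev norm,
\begin{equation}\label{eq:axis}
h\to h_0\quad\text{and}\quad\dot h=\calO(\sqrt m)=\calO(y)\qquad\text{as }y\to0 .
\end{equation}
At $y=R$ we have $\xi_t=Rh_t$ and $\xi_y=h-1+\dot h$. Thus $\norm{U(R)}_s\leq C_R\bigl(D(\tau_R)+\calI(\tau_R)^{1/2}\bigr)$, which we can make smaller than $\eps_0$.

\emph{Step 3: smoothness at the center.} Let $\zeta=y^2$ and $v=\partial_\zeta h=\dot h/(2\zeta)$. The function $a=m/\zeta$ is constant near $\zeta=0$. Dividing \eqref{eq:damped} by $\zeta$ gives
\begin{equation}\label{eq:fuchs}
4\zeta v_\zeta+(2d+4)v=\calF\coloneqq\calP-\avg{\calP}(h+2\zeta v),
\end{equation}
where $\calP=a\,h^\nu(h+2\zeta v)^{\gamma+1}h_{tt}-4(d-1)\zeta v^2/h$. By \eqref{eq:axis}, the functions $\sqrt\zeta\,v$ and $\calF$ are bounded in every Sobolev norm. Integrating $(\zeta^{1+d/2}v)_\zeta=\frac14\zeta^{d/2}\calF$ from $0$, we get
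\begin{equation}\label{eq:fuchs_integral}
v(\zeta)=\frac14\int_0^1\varrho^{d/2}\,\calF(\varrho\zeta)\der\varrho .
\end{equation}
Hence $v$ is bounded in every Sobolev norm. So $h$, $\zeta v$, $\zeta v^2$, and with them $\calF$, extend continuously to $\zeta=0$.

Let $\mathcal C^k$ be the space of functions which belong to $C^k([0,R^2];H^{s'}(\T))$ for every $s'$. If $\calF\in\mathcal C^k$, then $v\in\mathcal C^k$ by \eqref{eq:fuchs_integral} and $\zeta v_\zeta\in\mathcal C^k$ by \eqref{eq:fuchs}. The $\zeta$-derivatives of $h$, $\zeta v$ and $\zeta v^2$ are polynomials in $v$ and $\zeta v_\zeta$. These three functions therefore lie in $\mathcal C^{k+1}$, and so does $\calF$. By induction, $h$ is smooth in $(\zeta,t)$.

\emph{Step 4: small signals.} Let $a\equiv1$ and $h_0\to1$ in $C^\infty(\T)$. For each $s'$ the quantities \eqref{eq:three}, formed with $s'$, tend to $0$. So Step~2 eventually applies with $s'$ on all of $(-\infty,\tau_R]$. It follows that $h-1$ and $\sqrt\zeta\,v$ tend to $0$ in every Sobolev norm, uniformly in $\zeta$. Then $\calF\to0$ in $\mathcal C^0$, and the induction of Step~3 gives $\calF\to0$ and $h\to1$ in every $\mathcal C^k$.
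\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:small}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:scaling} we may assume $T=2\pi$. Put
\[
h_0=p_0^{-1/(d\gamma)}\big/\avg{p_0^{-1/(d\gamma)}} .
\]
Take $s_*,R,\eps_0$ from Proposition~\ref{prop:cladding}, say for $j_0=1$ and $\beta_0=\delta=\frac12$. Proposition~\ref{prop:core} with $s=s_*$ provides $a$ and $r$ on $[0,R]$, and Proposition~\ref{prop:cladding} continues them to $[0,\infty)$. Near $y=R$ we have $a=1$ and the Cauchy data agree, so the resulting functions are smooth.

Since $\xi$ is rapidly decreasing and all derivatives of $a$ are bounded, $\avg{Q}$ is rapidly decreasing. We apply Proposition~\ref{prop:reconstruction} with
\begin{equation}\label{eq:P}
P(y)=\exp\Bigl(\gamma\int_y^\infty\avg{Q}\Bigr)
\end{equation}
and obtain a smooth, radial, periodic solution of \eqref{eq:euler}. Its central pressure $P(0)h_0^{-d\gamma}$ is a positive multiple of $p_0$. In particular the solution is not stationary.

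The functions $\Phi-\bfy$, $J-1$ and $P-1$ are rapidly decreasing. By \eqref{eq:ansatz}, so are $\bfu$, $p-1$ and $\rho-\gamma a$ as functions of $(\bfy,t)$. Moreover $\abs{\bfx}-\abs{\bfy}$ is bounded, and the inverse of $(\bfy,t)\mapsto(\Phi,t)$ has bounded derivatives of every positive order. Together with Proposition~\ref{prop:cladding}(a), this gives the claimed decay in the variables $(\bfx,t)$, with far field $(\gamma,1)$. Finally we use \eqref{eq:scaling}, choosing $\lambda_1$ to make the far field density equal to $\bar\rho$ and $\lambda_2$ to make the central pressure equal to $p_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
A fixed scaling \eqref{eq:scaling} changes the left side of \eqref{eq:small} by a bounded factor. So let $T=2\pi$ and $(\bar\rho,\bar p)=(\gamma,1)$. Take $s_*,R,\eps_0$ from Proposition~\ref{prop:cladding} for the parameters $j_0$, $\beta_0$ and some $\delta'\in(0,1)$. We repeat the previous construction for $p_0=1+\eps\varphi$, without the final scaling.

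As $\eps\to0$ we have $h_0\to1$ in $C^\infty(\T)$. By Proposition~\ref{prop:core} we can take $a\equiv1$ on $[0,R]$, and then $h\to1$ smoothly there. In particular $U(R)\to0$ in $C^\infty(\T)$. Proposition~\ref{prop:cladding}(c) and \eqref{eq:P} now show that
\[
(1+y)\,\partial^\alpha\bigl(\Phi-\bfy,\ \Phi_t,\ J-1,\ P-1\bigr)\to0\quad\text{uniformly, for }\abs{\alpha}\leq j_0 .
\]
By \eqref{eq:ansatz}, the chain rule and Proposition~\ref{prop:cladding}(b), the left side of \eqref{eq:small} is at most $C\delta'+o(1)$ as $\eps\to0$. Here $C$ depends only on $j_0,d,\gamma$. It remains to choose $\delta'<\delta/C$.
\end{proof}

\section{Nonexistence for faster decay of the entropy}\label{sec:nonexistence}

\begin{proof}[Proof of Theorem~\ref{thm:nonexistence}]
Suppose that such a breather exists. By \eqref{eq:scaling} we may assume $T=2\pi$ and $\bar p=1$. In this proof $r=\abs{\bfx}$ is the independent variable. Let $b=\ee^{-S/\gamma}=\rho\,p^{-1/\gamma}$ and $\psi(p)=\int_1^pq^{-1/\gamma}\der q$. For radial solutions, \eqref{eq:euler} implies
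\[
(\rho u)_t+(\rho u^2+p)_r=-\tfrac{d-1}{r}\rho u^2,\qquad
(bu)_t+\bigl(\tfrac12bu^2+\psi(p)\bigr)_r=-\tfrac12b_ru^2 .
\]
We subtract these identities and average in time. The function
\[
E(r)=\bigl\langle(p^{1/\gamma}-\tfrac12)\,bu^2+p-1-\psi(p)\bigr\rangle
\]
then satisfies $E'=\bigl\langle(\tfrac12b_r-\tfrac{d-1}{r}\rho)u^2\bigr\rangle$. By strict concavity of $\psi$ we have $p-1-\psi(p)\geq0$, with equality only for $p=1$. Consider a radius at which $\min_tp\geq\frac23$. There $E\geq\frac16\avg{bu^2}$, and $E=0$ only if $u=0$ and $p=1$ for all $t$. Since $b_r=-bS_r/\gamma$ and $p$ is bounded, we also have at such radii
\begin{equation}\label{eq:liouville}
\abs{E'}\leq C\Bigl(\max_t\abs{S_r}+\frac{d-1}{r}\Bigr)E .
\end{equation}
This applies to all large $r$.

In case (i), \eqref{eq:liouville} shows that $r^KE(r)$ is nondecreasing for some $K$ and all large $r$. By assumption it tends to $0$. In case (ii) the same two statements hold for $E(r)\exp\bigl(C\int_0^r\max_t\abs{S_r}\bigr)$. In both cases $E=0$ for large $r$.

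Let $r_*$ be the infimum of all $r_1>0$ such that $u=0$ and $p=1$ for $r\geq r_1$. If $r_*>0$, then $E(r_*)=0$ and \eqref{eq:liouville} holds near $r_*$. By Gronwall's lemma $E$ vanishes near $r_*$, contrary to the definition of $r_*$. Hence $\bfu\equiv0$ and $p\equiv1$, and then $\rho_t=0$. So the solution is stationary, which is a contradiction.
\end{proof}

\appendix

\section{Calculus inequalities and local theory}\label{app:local}

We use the following Moser inequalities on $\T$ for $s\geq1$; see \cite[Section~2.1]{Majda} or \cite[Chapter~13, \S3]{Taylor}:
\begin{equation}\label{eq:moser}
\begin{aligned}
\norm{\partial_t^if\,\partial_t^jg}_0&\leq C_s\bigl(\norm{f}_\infty\norm{g}_s+\norm{f}_s\norm{g}_\infty\bigr)\qquad(i+j\leq s),\\
\norm{[\partial_t^s,f]g}_0&\leq C_s\bigl(\norm{f_t}_\infty\norm{g}_{s-1}+\norm{f_t}_{s-1}\norm{g}_\infty\bigr),\\
\norm{\partial_t^s\Psi(f)}_0&\leq C\norm{\partial_t^sf}_0 .
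\end{aligned}
\end{equation}
In the last line $f$ may be vector-valued, $\Psi$ is smooth near a compact set containing the range of $f$, and $C$ depends on $s$, $\Psi$ and this set.

We also use the local theory of symmetrizable quasilinear hyperbolic systems on the circle \cite{Kato}, \cite[Theorems~2.1 and~2.2]{Majda}, \cite[Chapter~16]{Taylor}. It says the following. Smooth data with values in a compact subset of the region of hyperbolicity have a unique local solution. Its interval of existence depends only on this subset, on bounds for the coefficients, and on the $H^2$-norm of the data. As long as the solution stays in a compact subset and is bounded in $H^2$, each higher norm is bounded in terms of its initial value.

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Only the nonlocal factor $\avg{Q}$ needs attention. For a given continuous function $g(y)$, the equation $r_{yy}=Q+g\,r_y$ is a first order system for $\mathcal U=(r,r_t,r_y)$. In the region $r,r_y>0$ it has the symmetrizer $\operatorname{diag}(1,ac,1)$. So it is solvable on an interval $[y_0,y_0+\ell]$, where $\ell$ depends only on $I$, $a$, $\sup\abs{g}$, lower bounds for the data and their $H^2$-norm. The energy estimate for the difference of two solutions with the same data gives
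\[
\norm{\mathcal U-\tilde{\mathcal U}}_1\leq C\ell\sup\abs{g-\tilde g}.
\]
Moreover $\abs{\avg{Q}-\avg{\tilde Q}}\leq C\norm{\mathcal U-\tilde{\mathcal U}}_1$. For small $\ell$ the map $g\mapsto-\avg{Q}$ is therefore a contraction of a large ball in $C([y_0,y_0+\ell])$. Its fixed point gives the unique local solution of \eqref{eq:profile}, which is smooth in $y$ by the equation.

Evenness in $t$ follows from uniqueness. Averaging \eqref{eq:profile} gives $\avg{r_y}'=\avg{Q}(1-\avg{r_y})$, so $\avg{r_y}=1$ and $\avg{r}=y$ persist. Under the bounds in the lemma, $\avg{Q}$ stays bounded. Continuation to $I$ and the higher order bounds then follow from the theory quoted above.
\end{proof}

\section{The nonlinear heat equation}\label{app:heat}

\begin{proof}[Proof of Lemma~\ref{lem:heat}]
Let $\psi(\varsigma,t)$ be the local smooth solution of the parabolic problem
\[
d\,\psi_\varsigma=\psi^\kappa\psi_{tt},\qquad\psi|_{\varsigma=0}=h_0
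\]
on $\T$; see \cite[Chapter~15]{Taylor}. It is even in $t$ by uniqueness. The function $v=\psi_t$ solves $d\,v_\varsigma=(\psi^\kappa v_t)_t$. The maximum principle gives
\[
\min h_0\leq\psi\leq\max h_0,\qquad\norm{v}_\infty\leq\norm{h_0'}_\infty .
\]
Since $\avg{v}=0$, for $j\geq0$ we have
\[
\tfrac d2\,\partial_\varsigma\norm{v}_j^2=-\avg{\psi^\kappa(\partial_t^{j+1}v)^2}-\bigl\langle\partial_t^{j+1}v\cdot[\partial_t^j,\psi^\kappa]v_t\bigr\rangle .
\]
For $j=0$ the commutator vanishes, so $\norm{v}_0\leq\ee^{-\lambda_0\varsigma}\norm{h_0'}_0$ for some $\lambda_0>0$. For $j\geq1$ the commutator is a linear combination of the products $\partial_t^i(\psi^\kappa)_t\,\partial_t^{j-i}v$ with $0\leq i<j$. Both $(\psi^\kappa)_t$ and $v$ are bounded, so by \eqref{eq:moser} its $L^2$-norm is at most $C\norm{v}_j$. Young's inequality and interpolation of $\norm{v}_j$ between $\norm{v}_0$ and $\norm{v}_{j+1}$ give
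\[
\partial_\varsigma\norm{v}_j^2\leq-C^{-1}\norm{v}_j^2+C\norm{v}_0^2 .
\]
Hence $\psi$ exists for all $\varsigma\geq0$, and $\norm{v}_j\leq C\ee^{-\lambda_j\varsigma}\norm{h_0'}_j$ for some $\lambda_j>0$.

Now put $G=\psi/\avg{\psi}$ and $\sigma=\int_0^\varsigma\avg{\psi}^\kappa$. Then
\[
d\,G_\varsigma=\avg{\psi}^\kappa\bigl(G^\kappa G_{tt}-\avg{G^\kappa G_{tt}}G\bigr),
\]
so $G$ solves \eqref{eq:heat} as a function of $\sigma$. The ratio $\sigma/\varsigma$ lies between $(\min h_0)^\kappa$ and $(\max h_0)^\kappa$. Since $\norm{G-1}_k=\norm{v}_{k-1}/\avg{\psi}$, all claims follow.
\end{proof}

\end{document}
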